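# A short proof of the Wong–Zhu theorem on total weight choosability, and the (1,3)-conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Wong and Zhu proved that a connected $d$-degenerate graph is $(1,k)$-choosable for every prime $k>d\ge 2$, provided it is non-bipartite or has two non-adjacent vertices with degree sum less than $k$. We prove this by a single linear change of variables modulo $k$, with no permanents. The same idea shortens their theorems on edge lists of size two. A separate argument, short but not elementary, then shows that every graph without isolated edges is $(1,3)$-choosable.

## 1. Introduction

Graphs are finite and simple. A weighting $\phi:V\cup E\to\mathbb R$ of $G=(V,E)$ is *proper* if the sums $\phi(v)+\sum_{e\ni v}\phi(e)$ differ at adjacent vertices. The graph is *$(k,k')$-choosable* if a proper weighting can be chosen from any lists of $k$ reals on the vertices and $k'$ reals on the edges. It is *$d$-degenerate* if its vertices can be ordered so that each has at most $d$ earlier neighbours.

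The main theorem of Wong and Zhu [WZ15, Theorem 1] is the following.

**Theorem 1.** *Let $G$ be a connected $d$-degenerate graph, and let $k$ be a prime with $k>d\ge2$. Suppose that either $G$ is non-bipartite, or $G$ is bipartite and has two non-adjacent vertices whose degrees sum to less than $k$. Then $G$ is $(1,k)$-choosable.*

### Previous results

Wong and Zhu [WZ11] conjectured that every graph without isolated edges is $(1,3)$-choosable. This strengthens the list 1-2-3 conjecture of Bartnicki, Grytczuk and Niwczyk [BGN], whose non-list version was proved by Keusch [K].

For graphs without isolated edges, Pan and Yang [PY] proved $(1,2d)$-choosability in the $d$-degenerate case, $d\ge 2$. Cao [C] proved $(1,17)$-choosability in general, and Zhu [Z] improved this to $(1,5)$. Deng [De] records Zhu's bound as the best known and both list conjectures as open.

Zhu's theorem implies Theorem 1 for $k\ge5$, by a much longer argument, but it does not cover $k=3$. The simplest earlier proof of the whole of Theorem 1 that I know is the original one. It has four stages:

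1. Translate coefficients of a polynomial into permanents.
2. Construct two auxiliary matrices and evaluate their permanents.
3. Rewrite their columns as alternating sums along paths and odd cycles.
4. Expand by multilinearity and discard the permanents divisible by $k!$.

### What is new

**The simpler proof of Theorem 1 is Section 2.** It uses only the Combinatorial Nullstellensatz and linear algebra, and nothing from later sections. It also proves the algebraic form of the theorem [WZ15, Theorem 2] and extends it to odd prime powers.

We keep Wong and Zhu's polynomial, their vertex ordering and their idea of working modulo $k$. The four stages above are replaced by one substitution, after which we read off a leading monomial. No coefficient has to be evaluated. The substitution is justified by the classical fact that, in characteristic $p$, the ideal generated by the $p$-th powers of the variables does not depend on the choice of linear coordinates. For related arguments on nowhere-zero points, see [AT, J].

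Section 3 uses the same ideal to reprove the two other theorems of [WZ15] on degenerate graphs. In particular, the longest proof in that paper, which uses "comb-plus" subgraphs, becomes a few lines.

Section 4 removes the hypotheses of Theorem 1 and so proves both list conjectures.

**Theorem 2.** *Every graph without isolated edges is $(1,3)$-choosable.*

Its proof uses classical theorems of algebraic geometry. It is offered as a strengthening of Theorem 1, and the claim of greater simplicity is not made for it.

### Notation

A polynomial *has* a monomial if that monomial's coefficient is nonzero. We use the following form of Alon's theorem.

**Combinatorial Nullstellensatz** [A]. *If a real polynomial $f$ has a monomial $\prod x_i^{a_i}$ of degree $\deg f$, and $S_i\subseteq\mathbb R$ satisfy $|S_i|>a_i$, then $f$ is nonzero at some point of $\prod S_i$.*

Take $V=\{1,\dots,n\}$ and a variable $x_e$ for each edge. Put
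$$
s_v=\sum_{e\ni v}x_e,\qquad P=\prod_{uv\in E,\ u<v}(s_v-s_u).
$$
For fixed vertex weights $w_v$, a weighting is proper exactly when $\prod(s_v+w_v-s_u-w_u)\ne0$. The part of degree $|E|$ of this product is $P$. Hence $G$ is $(1,k)$-choosable whenever $P$ has a monomial with all exponents less than $k$.

## 2. Proof of Theorem 1

Number the vertices so that each has fewer than $k$ earlier neighbours. In the bipartite case, move the two given vertices to positions $n-1$ and $n$. This keeps the property, since their degrees are less than $k$.

Work over $\mathbb F_k$, and suppose that every monomial of $P$ is divisible by some $x_e^k$. We have
$$
(c_1y_1+\dots+c_ry_r)^k=c_1^ky_1^k+\dots+c_r^ky_r^k .
$$
So, whichever linear forms in new variables $y_i$ we substitute for the $x_e$, every monomial of the result is divisible by some $y_i^k$. We give a substitution for which this fails.

A relation $\sum c_vs_v=0$ says that $c_u=-c_v$ on every edge $uv$. As $G$ is connected and $k$ is odd, there is no nontrivial relation if $G$ is non-bipartite. If $G$ is bipartite, the only relation, up to a scalar, is $\sum\pm s_v=0$, with signs given by the bipartition.

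Put $r=n$ in the first case and $r=n-1$ in the second. Then $s_1,\dots,s_r$ are linearly independent, so we can substitute linear forms for the $x_e$ to make
$$
s_1=y_1,\quad\dots,\quad s_r=y_r .
$$
In the bipartite case this gives $s_n=\pm y_1\pm\dots\pm y_{n-1}$.

For an edge $uv$ with $u<v$, the last variable occurring in $s_v-s_u$ is now $y_{\min(v,r)}$. This is clear if $v\le r$. If $v=n>r$, non-adjacency gives $u\neq n-1$, so $y_{n-1}$ is not cancelled.

The product of these last variables is the lexicographically leading monomial of the substituted polynomial. Its exponent of $y_v$ is the number of earlier neighbours of $v$, except that in the bipartite case the exponent of $y_{n-1}$ is $\deg(n-1)+\deg(n)$. All these exponents are less than $k$, a contradiction.

Thus $P$ has a monomial with all exponents less than $k$ over $\mathbb F_k$, and hence over $\mathbb Z$. ∎

*Remark.* If $k$ is a power of an odd prime $p$, the same proof works over $\mathbb F_p$.

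## 3. Edge lists of size two

The following are Theorems 5 and 3 of [WZ15].

**Theorem 3.** *Let $p=d+1$ be prime, and suppose that each vertex $v$ of $G$ has $d_v\le d$ earlier neighbours.*

*(a) If $d\ge2$, then $G$ is $(d,2)$-choosable.*

*(b) One can attach at most $d-d_v$ leaves to each vertex $v$ so that the resulting graph is $(1,2)$-choosable.*

The condition $d\ge2$ in (a) is not stated in [WZ15], but it is needed because $K_2$ is not $(1,2)$-choosable.

We use one observation, here and in Section 4. A connected graph that is not a tree has a connected spanning subgraph $H$ with exactly one cycle. For such an $H$,
$$
\text{there are exactly two bijections } e:V\to E(H)\text{ with }v\in e(v)\text{ for all }v. \tag{1}
$$
Indeed, each vertex off the cycle must take its edge towards the cycle, and the cycle can be traversed in two directions.

**Proof of Theorem 3.** Introduce vertex variables $x_v$, and put
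$$
t_v=x_v+s_v,\qquad Q=\prod_{uv\in E,\ u<v}(t_v-t_u),\qquad a_v=d-d_v .
$$
Modulo $p$ and the $p$-th powers of all variables, we have $t_u^{d+1}\equiv0$. Hence $t_u^d(t_v-t_u)\equiv t_u^dt_v$. Multiplying the factors in increasing order of $v$ gives
$$
Q\prod_v t_v^{a_v}\equiv\prod_v t_v^d. \tag{2}
$$

(a) We may assume that $G$ is connected. A tree is $(2,1)$-choosable, by choosing the vertex weights greedily from a root. Otherwise, take $H$ as in (1) and put
$$
M=\prod_v x_v^{d-1}\prod_{e\in E(H)}x_e .
$$
All exponents of $M$ are less than $p$. Its coefficient on the right of (2) is $2d^n\not\equiv0\pmod p$. So $Q$ has a monomial dividing $M$, and the Nullstellensatz applies.

(b) For $b\in\mathbb Z_{\ge0}^V$, let $c(b)$ be the coefficient of $\prod_vx_v^{b_v}\prod_ex_e$ in $Q\prod_vt_v^{b_v}$. There is only one way to assign each edge to one of its ends so that every $v$ receives $d_v$ edges: the last vertex takes all its edges, and so on downwards. Hence (2) gives
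$$
c(a)\equiv\prod_v\frac{d!}{a_v!}\not\equiv0\pmod p .
$$

As in [WZ15], we finish by minimality. Choose a coordinatewise minimal $b\le a$ with $c(b)\ne0$, and attach $b_v$ leaves to each $v$. Substitute for $x_v$ the sum of the new edge variables at $v$. The polynomial $P$ of the new graph is then
$$
\pm\, Q\prod_v\ \prod_{f\text{ new at }v}(t_v-x_f).
$$
Expand the double product. A term that selects $t_v$ exactly $b'_v$ times for each $v$ contributes $\pm c(b')\prod_v b'_v!$ to the coefficient of the product of all edge variables. By minimality, only the single term with $b'=b$ contributes. So this coefficient is nonzero. ∎

## 4. Proof of Theorem 2

Theorem 2 follows from a general statement about linear forms.

**Proposition 4.** *Let $\ell_1,\dots,\ell_m$ be complex linear forms in $x_1,\dots,x_m$ such that the coefficient $a_i$ of $x_i$ in $\ell_i$ is nonzero for every $i$. Then $F=\ell_1\cdots\ell_m$ has a monomial with all exponents at most $2$.*

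### 4.1 Deduction of Theorem 2

We may assume that $G$ is connected and has at least three vertices. If $G$ is a tree, apply Theorem 1 with $d=2$, $k=3$ and two leaves. Otherwise, fix an injection $v\mapsto e(v)$ as in (1).

For an edge $uv$, the variable $x_f$ occurs in $s_v-s_u$ exactly when $f$ is *adjacent* to $uv$, that is, shares exactly one end with it. By Proposition 4, it suffices to find a permutation of $E$ sending each edge to an adjacent edge. We check Hall's condition.

Let $S\subseteq E$, and let $N(S)$ be the set of edges adjacent to some edge of $S$. The set $I=S\setminus N(S)$ is a matching. For each $uv\in I$, choose one of $e(u),e(v)$ that differs from $uv$. This edge is adjacent to $uv$, so it lies in $N(S)\setminus S$. The chosen edges are distinct, because $I$ is a matching and $e(\cdot)$ is injective.

Thus $|N(S)\setminus S|\ge|S\setminus N(S)|$, so $|N(S)|\ge|S|$. Hall's theorem gives the permutation. ∎

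### 4.2 Three classical results

Let $U\subseteq\mathbb C^m$ be the complement of finitely many linear hyperplanes $\{h=0\}$.

* **Hironaka** [H]. We can write $U=X\setminus D$, where $X$ is smooth and projective and $D$ is a divisor with simple normal crossings.

We work in the analytic topology and write $\Omega^i=\Omega_X^i(\log D)$. In local coordinates with $D=\{z_1\cdots z_r=0\}$, this sheaf is free on the $i$-fold wedge products of
$$
\frac{dz_1}{z_1},\ \dots,\ \frac{dz_r}{z_r},\ dz_{r+1},\ \dots,\ dz_m. \tag{3}
$$

* **Deligne** [D, 3.2.13]. For every $q$, we have $\dim H^q(U,\mathbb C)=\sum_{i+j=q}\dim H^j(X,\Omega^i)$.
* **Brieskorn** [B]. The algebra $H^*(U,\mathbb C)$ is generated by the classes of the forms $dh/h$.

Let $A^q$ be the span of the $q$-fold wedge products of the forms $dh/h$. The zeros and poles of each $h$ on $X$ lie in $D$, so $A^q\subseteq H^0(X,\Omega^q)$. The last two results give
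$$
\dim H^q(U,\mathbb C)\le\dim A^q\le\dim H^0(X,\Omega^q)\le\dim H^q(U,\mathbb C).
$$
Equality holds throughout, and therefore
$$
H^0(X,\Omega^i)=A^i,\qquad H^j(X,\Omega^i)=0\quad(j>0). \tag{4}
$$
This observation, and its use to compute twisted cohomology, are due to Esnault, Schechtman and Viehweg [ESV].

### 4.3 Proof of Proposition 4

Take the forms $h$ to be $x_1,\dots,x_m,\ell_1,\dots,\ell_m$, and put
$$
\Phi=\prod_{i=1}^m\Big(\frac{\ell_i}{x_i}\Big)^2,\qquad
\omega=\frac{dx_1}{x_1}\wedge\dots\wedge\frac{dx_m}{x_m}.
$$
We show that $\omega$ is cohomologous on $U$ to $\Phi\eta$ for some $\eta\in A^m$, and then integrate over a torus.

**Step 1: changing orders of vanishing.** This step is standard; compare [EV, §2]. For a divisor $B=\sum b_ZZ$ supported on $D$, put
$$
K_B=\Omega^\bullet\otimes\mathcal O_X(-B).
$$
Its local sections are the forms $z^b\alpha$, where $\alpha$ is logarithmic and $z^b$ is the Laurent monomial defining $B$. It is a complex under the exterior derivative $d$.

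We claim that if $b_Z\neq0$, then the inclusion $K_{B+Z}\subseteq K_B$ is a quasi-isomorphism. The quotient complex is zero away from $Z$. Near a point of $Z$, choose coordinates as in (3) with $Z=\{z_1=0\}$, and let $\theta=z_1\,\partial/\partial z_1$.

Contraction $\iota_\theta$ preserves both complexes. The Lie derivative $d\iota_\theta+\iota_\theta d$ kills the forms (3), and for holomorphic $f$,
$$
\theta(z^bf)=b_Z\,z^bf+z_1z^b\,\frac{\partial f}{\partial z_1}.
$$
So $d\iota_\theta+\iota_\theta d$ acts on the quotient as multiplication by $b_Z\ne0$. The quotient is therefore exact, which proves the claim.

Now take
$$
B=\operatorname{div}\Phi=\sum b_ZZ,\qquad C=\sum\min(b_Z,1)\,Z .
$$
We can pass from $C$ to $B$ by repeatedly raising a positive coefficient by one. Hence $K_B\subseteq K_C$ is a quasi-isomorphism.

**Step 2: $\omega$ is a global section of $K_C^m$.** The form $\omega$ is a global section of the line bundle $\Omega^m$. We need only show that this section vanishes along every $Z$ with $b_Z>0$.

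Along such a $Z$ the function $\Phi$ vanishes, so some factor $\ell_i/x_i$ vanishes. Since $a_i\ne0$,
$$
\omega=\frac{\ell_i}{a_ix_i}\cdot
\Big(\frac{dx_1}{x_1}\wedge\dots\wedge\frac{d\ell_i}{\ell_i}\wedge\dots\wedge\frac{dx_m}{x_m}\Big),
$$
with $d\ell_i/\ell_i$ in position $i$. The form in parentheses is also a global section of $\Omega^m$, so $\omega$ has the required zero.

**Step 3: finding $\eta$.** The form $\omega$ is closed, so it defines a hypercohomology class in $\mathbb H^m(X,K_C)$. By Step 1, this class comes from $\mathbb H^m(X,K_B)$.

Each term $K_B^i=\Phi\,\Omega^i$ is isomorphic to $\Omega^i$ as a sheaf. By (4), it has no higher cohomology, and its global sections are $\Phi A^i$. Thus the complex $(\Phi A^\bullet,d)$ computes $\mathbb H^*(X,K_B)$, and our class is represented by $\Phi\eta$ for some $\eta\in A^m$.

On $U$, both $K_B$ and $K_C$ restrict to the holomorphic de Rham complex. Hence
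$$
[\omega]=[\Phi\eta]\quad\text{in }H^m(U,\mathbb C). \tag{5}
$$

**Step 4: extracting a coefficient.** A nonzero wedge product of $m$ forms $dh/h$ is a constant multiple of $dx_1\wedge\dots\wedge dx_m$ divided by the product of $m$ different members of the list $x_1,\dots,x_m,\ell_1,\dots,\ell_m$. So $\eta=(g/F)\,\omega$ for some polynomial $g$, and
$$
\Phi\eta=\frac{Fg}{x_1^2\cdots x_m^2}\,\omega .
$$

For small $\varepsilon>0$, the torus $T=\{x:|x_j|=\varepsilon^j\text{ for all }j\}$ lies in $U$, because on $T$ the nonzero term of smallest index in each $\ell_i$ dominates the sum of the others. Integrate (5) over $T$ and divide by $\int_T\omega\ne0$. This shows that the coefficient of $x_1^2\cdots x_m^2$ in $Fg$ is $1$. Hence $F$ has a monomial dividing $x_1^2\cdots x_m^2$. ∎
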